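\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Normal numbers with almost optimal discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b\ge 2$ be an integer and, for a real number $\alpha$, let $D_N(\alpha)$ be the discrepancy of the first $N$ fractional parts $\{b^k\alpha\}$. In 1955, Korobov asked how fast $D_N(\alpha)$ can decay. By a theorem of Schmidt, $ND_N(\alpha)\gg\log N$ infinitely often, and in 1999 Levin constructed a number with $ND_N(\alpha)\ll(\log N)^2$. We prove that in every base there is a number with $ND_N(\alpha)\le(\log N)^{1+o(1)}$. Hence the optimal power of the logarithm in Korobov's problem is $1$.
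\end{abstract}
\maketitle

\section{Introduction}
Given an integer $b\ge2$ and a real number $\alpha$, set
$$D_N(\alpha)=\sup_{I}\left|\frac{\#\{0\le k<N:\{b^k\alpha\}\in I\}}{N}-|I|\right|,$$
where $I$ runs over the subintervals of $[0,1)$. The number $\alpha$ is {\em normal} in base $b$ if and only if $D_N(\alpha)\to0$, and Korobov~\cite{K} asked for the fastest possible rate of convergence. For almost every $\alpha$ the rate is roughly $N^{-1/2}$. On the other hand, a theorem of Schmidt~\cite{S}, valid for all sequences, gives $ND_N(\alpha)\gg\log N$ for infinitely many $N$.

The best known upper bound is due to Levin~\cite{L}, who used Pascal's triangle modulo $2$ to obtain $ND_N(\alpha)\ll(\log N)^2$. Becher and Carton~\cite{BC} extended this bound to all numbers built from nested perfect necklaces. Hofer and Larcher~\cite{HL1,HL2} proved that $(\log N)^2$ is the exact order for Levin's numbers in prime bases, and they asked whether the optimal order is $\log N$, $(\log N)^2$ or something in between. We show that Schmidt's exponent is the correct one.

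\begin{theorem}\label{thm:main}
For every integer $b\ge2$ there is a real number $\alpha$ such that
$$D_N(\alpha)\le\frac{(\log N)^{1+o(1)}}{N}\qquad(N\to\infty).$$
\end{theorem}

\begin{remark}
The theorem determines the answer to Korobov's question up to a factor $(\log N)^{o(1)}$. It does not decide whether $ND_N(\alpha)\ll\log N$ is attainable.
\end{remark}

We keep Levin's idea of listing words that depend linearly on the digits of their index. In his list of $b^n$ words of length $n$, a given word of length $j$ occurs once at each position in every aligned group of $b^j$ entries. This leaves a bounded error for each position and each $j$, hence $n^2$ in total. We impose linear relations, called checks, whose right-hand sides are digits of the position. As a result, in any group a word of length $j$ is essentially confined to $n^{1+o(1)}/j$ positions, while its overall frequency remains correct. The words in our list are circular, so they must then be joined into one. The joining leaves about $n$ words unfinished at each moment, and we cancel their contribution by changing single letters and undoing the changes later.

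Section 2 contains three auxiliary lemmas. In Section 3 we construct the list, and in Section 4 we estimate its discrepancy. Section 5 joins the words and proves Theorem~\ref{thm:main}.

\section{Preparation}
Our first lemma uses the additivity of the Frobenius map, in the manner of Alon and Tarsi~\cite{AT}.

\begin{lemma}\label{lem:avoid}
Let $\F$ be a finite field of characteristic $p$, let $Q$ be a power of $p$ and let $\Psi$ be a finite family of nonconstant affine functions on $\F^k$. Suppose that $\Psi$ splits into $c$ subfamilies with linearly independent linear parts and one subfamily in which each variable occurs fewer than $Q$ times. If $|\F|\ge Qp^c$, there is a point at which no member of $\Psi$ vanishes.
\end{lemma}
\begin{proof}
Set $\mathfrak m_Q=(x_1^Q,\ldots,x_k^Q)$. This ideal is invariant under linear changes of variables, so a product $F'$ of independent linear forms is not in $\mathfrak m_p$. We claim that $FF'\notin\mathfrak m_{Qp}$ for every homogeneous $F\notin\mathfrak m_Q$. Multiplying $F$ by a monomial, we may assume that it contains $(x_1\cdots x_k)^{Q-1}$. By homogeneity, this is its only monomial with all exponents $\equiv-1\pmod Q$. The monomials of $FF'^Q$ with that property are therefore those of $(x_1\cdots x_k)^{Q-1}F'^Q$, and one of them has all exponents below $Qp$. This proves the claim. By induction, the product of the members of $\Psi$ has a monomial of top degree with all exponents below $|\F|$. This monomial survives reduction modulo the polynomials $x_i^{|\F|}-x_i$.
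\end{proof}

From now on we fix $b$ and a large integer $T$. A {\em triangle} is a set
$$\Delta(y,y',d)=\{(i,j)\in\mathbb R^2: i\le y,\ i+j\ge y',\ j\le d\}.$$
It describes the intervals $[i,i+j]$ that contain $[y,y']$ and have length at most $d$. By Vitali's covering theorem, the open unit square contains finitely many disjoint triangles of total area greater than $1-1/T$. Choose a power $M\ge T$ of $b$ so large that the closed squares of the grid $M^{-1}\Z^2$ lying in the interiors of these triangles have total area at least $1-2/T$. The union of such squares in a triangle is its {\em core}.

Put $\ell=M^3$. Let $0<a<\ell$, write $a=a_1+a_2M+a_3M^2$ in base $M$, and let $H=b^s$ with $s\equiv a_3\pmod M$. Put a scaled copy of our configuration in each square of the grid $H\Z^2+(a_1,a_2)H/M$ that lies in the strip $4H\le j\le4b^MH$. The resulting triangles have {\em layer} $a$ and {\em scale} $H$. Layer $0$ is empty.

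\begin{lemma}\label{lem:tri}
There is $c_0>0$ such that a triangle of scale $H$ has distance at least $c_0H$ from the boundary of its square and from the other triangles of its layer, and its core has distance at least $c_0H$ from its boundary. Every point $(i,j)$ with $j>0$ lies in a core for all but $4\ell/T$ of the layers.
\end{lemma}
\begin{proof}
The first statement is clear. There is at most one $H=b^s$ with $3H\le j\le5H$. For each $a_3\not\equiv s\pmod M$, the squares containing $(i,j)$ lie in the relevant strip, so $(i,j)$ is in a core for a proportion at least $1-2/T$ of the pairs $(a_1,a_2)$. This leaves at most $M^2+2\ell/T+1$ layers.
\end{proof}

Let $q$ be a power of $b$, sufficiently large in terms of $b$ and $T$, and set
$$G=q^\ell,\quad D=\ell T,\quad n=G^T=q^D,\quad L=G^4n,\quad\sigma=\lceil8\ell/T\rceil.$$
Constants implied by $O$ and $\asymp$ may depend on $b$ and $T$. We write $X\lesssim Y$ if $X\le G^CY$ for an {\em absolute} constant $C$. Thus $(\log n)^{O(1)}\lesssim1$ and $q^{\sigma T}\lesssim1$, and since $T$ is large, our quantities $\lesssim1$ are at most $n^{1/10}$. The letters $0,\ldots,q-1$ are identified with the elements of a product of finite fields, one for each prime dividing $b$. Linear algebra is done in each field separately.

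We shall often use the theorem of Fine and Wilf~\cite{FW}: a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$. The next lemma is a quantitative relative of Krieger's marker lemma. Its proof uses the colour reduction of Linial~\cite{Li} and the ruling sets of~\cite{AGLP}.

\begin{lemma}\label{lem:mark}
Let $G\le h\le n$ and $P=\lfloor h/\log^3n\rfloor$, and consider an alphabet of $q+1$ letters. In every word of length $h$ with no period $\le P$ one can choose a position, its {\em marker}, with the following property. When a window of length $h$ slides along a word of length $O(h\log n)$, its locations split into $(\log n)^{O(1)}$ intervals, on each of which either the marker stays at one place of the long word, or the window stays in one factor with a period $\le P$.
\end{lemma}
\begin{proof}
Call a maximal factor of length at least $3P$ with a period $\le P$ a run. Distinct runs overlap in fewer than $2P$ letters, so the long word has $(\log n)^{O(1)}$ runs. If the window contains a run, mark the letter following its leftmost run, or the letter preceding that run if no letter follows. Each run of the long word causes $O(1)$ changes.

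Otherwise, factors of length $3P$ starting at most $P$ apart are distinct. Choose $n^2$ random functions from the words of length $3P$ to $\{1,\ldots,4P\}$. Since $(q+1)^{5P}2^{-n^2}<1$, we may assume that whenever a factor differs from its $2P$ nearest neighbours, one function separates it from all of them. Colour each position by the first such function and its value. Positions at most $P$ apart get different colours, and colours have $B=O(\log n)$ bits. For $s=1,\ldots,B$, delete each surviving position whose $s$-th bit is $1$ and which lies within $P$ of a survivor with $s$-th bit $0$ and the same later bits. By induction, after step $s$ the survivors that agree in the bits after the $s$-th are more than $P$ apart. Hence the final survivors are more than $P$ apart, and every position is within $BP$ of one. Survival depends only on the letters within distance $O(BP)=o(h)$. We mark the first survivor after the middle of the window.
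\end{proof}

\section{A list of circular words}
\subsection{Tracks and times}
We divide the circle $\Z/L\Z$ into {\em tracks} $X_{-T},\ldots,X_T$. For $1\le t<T$, let $X_t$ consist of the multiples of $G^t$ that are not multiples of $G^{t+1}$, and let $X_T$ consist of all multiples of $G^T$. Put $X_{-t}=1+X_t$, and let $X_0$ be the rest. If $\rho_t$ is the density of $X_t$, an arc of length $J$ contains $\rho_tJ$ points of $X_t$, up to an error of at most $2$. The tracks $1\le t\le T-4$ are called {\em hosts}.

Each track has {\em coordinates} $\tau_{t,0},\tau_{t,1},\ldots$, whose values are letters. The {\em level} of $\tau_{t,m}$ is $(m-\sigma)/\rho_t$, except that in a host we add $\ell/\rho_t$ when this number exceeds $G^{t+4}$. We keep the coordinates of level at most $2n$; there are between $n$ and $3n$ of them. For $0\le J\le2n$, the number $m_t(J)$ of coordinates of track $t$ with level at most $J$ satisfies
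\begin{equation}\label{eq:m}
|m_t(J)-(\rho_tJ+\sigma-\theta)|\le2,\qquad0\le\theta=\theta_t(J)\le\ell.
\end{equation}
Here $\theta=0$ unless $t$ is a host and $J>G^{t+4}$, and $\theta=\ell$ if $t$ is a host and $J\ge2G^{t+4}$.

A {\em time} $\tau$ is a choice of all coordinates. We sort the coordinates by level and read $\tau$ as an integer in base $q$, the lowest level being least significant. A {\em $J$-cell} is an interval of times obtained by fixing all coordinates of level greater than $J$. Set $\eta=\sum_{m<D}\tau_{0,m}q^m$.

For $\delta\in\{0,1\}$ we shall define a word $z_\delta(\tau)$ on $\Z/L\Z$, one track at a time in increasing order of $t$. Its restriction to $X_t$ will be
\begin{equation}\label{eq:z}
v_*+\sum_m\tau_{t,m}v_m.
\end{equation}
The vectors $v_*,v_m$ depend on the {\em history}, which consists of the coordinates of the tracks before $t$ and, if $t\ge1$, of $\delta$.

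\subsection{Partners}
In order to join the words later, we need some pairs of them to have a long common factor. Call a coordinate {\em low} if its level is at most $G^2$, and {\em high} otherwise. The {\em label} of a high coordinate of track $t$ is the last high coordinate of track $\min(t,0)-1$ that precedes it by at least two places, if there is one. A coordinate is {\em enabled} at time $\tau$ if it has no label, or if its label is the first nonzero high coordinate in the track of that label.

Cut the circle into $G^3$ {\em sectors} of length $Gn$, starting at $0$. Reserve one sector, which we attribute to track $0$. Assign to each coordinate two other sectors, called even and odd. Coordinates may share a sector only if they use it with the same parity, belong to the same track, and have distinct labels. Hence at most one of them is enabled at any time. There are $O(G^2)$ coordinates without a label, and each label is used $O(G)$ times. So the assignment is possible even if we prescribe, for each coordinate, the half of the circle that contains its sectors.

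We call $(\delta,\tau)$ and $(\delta',\tau')$ {\em partners} in a sector if $\tau'$ arises from $\tau$ by raising the enabled coordinate of that sector from $c$ to $c+1$, where $c$ has the parity of the sector. We require $(\delta,\delta')=(1,0)$ if this coordinate is a digit of $\eta$, and $\delta=\delta'$ otherwise. In the reserved sector, $(0,\tau)$ and $(1,\tau)$ are partners.

\subsection{Checks}
Fix a host $t$ and a history. The earlier tracks form a word $\bar z$ with a blank at each multiple of $G^t$. We attach a check to each triangle $\Delta(y,y',d)$ of scale $G^{t+3}\le H\le n$, with $y$ taken modulo $L$. Let $a$ be its layer.

Two triangles have the same {\em type} if they have the same layer and scale, differ by a horizontal translation in $H\Z$, and have $y$ in the same half of the circle. Number the types $\kappa=1,\ldots,K$, where $K=O(\log n)$, and number the triangles of each type $\iota=0,1,\ldots$ from left to right.

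Let $h$ be the largest power of $b$ not exceeding $H/\log n$, and let $R\ge G^{t+2}$ be the largest power of $G$ not exceeding $h$. The {\em shift} $s$ is $\eta\bmod R$, increased by $\delta q^m$ if $y$ lies in a sector of a digit $\tau_{0,m}$ of $\eta$ with $q^m<R$. The two {\em zones} of the check are the arcs of length $h$ beginning at $\lfloor y\rfloor+s$ and $\lfloor y'\rfloor+s$. A zone is {\em periodic} if $\bar z$ has a period $\le P=\lfloor h/\log^3n\rfloor$ on it. Such a period is a multiple of $G^t$. The marker of a periodic zone is the first position to its right at which its least period fails, the search being stopped at distance $8b^MH$. Any other zone has the marker given by Lemma~\ref{lem:mark}.

Let $\mu,\mu'$ be the markers of the left and right zones. The left {\em anchor} is the one of the $h$ positions preceding the left zone that is congruent to
$$G^{t+1}\lfloor\mu/G^{t+1}\rfloor+(2\kappa-1)\ell G^t\pmod h.$$
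The right anchor is defined likewise among the $h$ positions following the right zone, with $\mu'$ and $2\kappa$ in place of $\mu$ and $2\kappa-1$. If the right zone is periodic, the check also has a {\em slot}, the last position $x<\mu'$ with $x\equiv aG^t\pmod{\ell G^t}$. All these positions lie in $X_t$. The anchors of all checks are distinct, no slot is an anchor, and checks of different layers have different slots.

Let $m_0<m_1<\cdots$ be the indices $m\equiv\kappa\pmod K$ for which $\tau_{t,m}$ has level greater than $d$. We place the sectors of these coordinates in the half of the circle opposite to the type. Let $\phi(z)$ be the sum of the letters of $z$ at the anchors and the slot. The {\em check} is the equation
\begin{equation}\label{eq:check}
\phi(z)=\operatorname{dig}_a\bigl(\lfloor\mu'/G^{t+1}\rfloor\bigr)+f(\tau),\qquad f(\tau)=\sum_{k\ge0}\binom{\iota}{k}\tau_{t,m_k},
\end{equation}
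where $\operatorname{dig}_a$ is the digit of $q^a$ in base $q$. We also call the form $\phi$ a check. It is {\em frozen at level} $J\le2n$ if no $\tau_{t,m_k}$ has level at most $J$, so that $f$ is constant on $J$-cells. This holds if $J\le d$, and it implies $J<d+G^{t+1}$.

\begin{lemma}\label{lem:check}
Let $I$ be an arc of length at most $J\le2n$, beginning at $i$.
\begin{enumerate}[(i)]
\item Among the checks with both anchors in $I$, those frozen at level $J$ have distinct layers. The forms $f$ of the others are linearly independent on the coordinates of level at most $J$.
\item If $(i,l)$ lies in the core of a triangle, and $J$ and $|I|$ are $l+o(H)$, then its check is frozen at level $J$ and has both anchors in $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a frozen check with both anchors in $I$, the point $(i,J)$ is within $O(h)=o(H)$ of its triangle. So the first claim and (ii) follow from Lemma~\ref{lem:tri}. The checks of one type with both anchors in $I$ are consecutive. If there are $k\ge2$ of them, then $J-d\ge(k-2+c_0)H$, so at least $k$ coordinates of this type have level at most $J$. The same holds for $k=1$ if the check is not frozen. Finally, any $k$ consecutive rows of the first $k$ columns of Pascal's triangle have determinant $1$, and different types use different coordinates.
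\end{proof}

\subsection{Choice of the vectors}
\begin{proposition}\label{prop:vec}
The vectors in~\eqref{eq:z} can be chosen so that the following hold.
\begin{enumerate}[(i)]
\item Every word $z_\delta(\tau)$ satisfies all its checks.
\item Partners agree on an arc of length $n$ in the middle of their sector.
\item Let $I$ be an arc of length at most $J\le2n$ that contains $k$ points of $X_t$ and supports $\nu$ checks of track $t$ frozen at level $J$. Then the $v_m$ of level at most $J$ have rank at least $\min(m_t(J)-1,\,k-\nu)$ on $I$. For $t=0$ we may omit the $v_m$ with $m$ in any set $E\subseteq\{0,\ldots,D-1\}$, replacing $m_0(J)$ by $m_0(J)-|E|$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the middle of each sector take arcs $A_{-T}\supset\cdots\supset A_T$ of lengths between $n$ and $O(n)$, with margins so wide that a check meeting $A_t$ is determined by the letters in $A_{t-1}$. We arrange inductively that partners agree on $A_t$ in all tracks up to $t$.

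{\em Gluing.} Take a copy of $X_t$ for each history, and call it a circle. In a sector of a track before $t$, the partner relation matches some of the histories in pairs. Matched histories have the same shifts in that sector; this is the purpose of $\delta$. Hence each check meeting $A_t$ has an identical twin on the other circle. Identify the two circles along $A_t$, and also at the slots of the checks with both anchors in $A_t$, which we identify with their twins. In the resulting set $\mathcal X_t$ each point lies on at most two circles, and each check has a {\em pivot}, an anchor that occurs in no other check. Moreover:
\begin{itemize}
\item[$(*)$] If a linear combination of checks is supported on an arc $I$ of a circle, then every check in it belongs to that circle and has both anchors in $I$.
\end{itemize}
Indeed, its pivot lies in $I$, and its other anchor can be shared only with a twin whose pivot is off the circle.

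We choose $v_*$ and the $v_m$ as functions on $\mathcal X_t$. Item (i) amounts to prescribing the value of every $\phi$ on each of these vectors, which is possible thanks to the pivots. Subject to this, $v_*$ is arbitrary.

{\em The inductive step.} Let $V$ be the span of $v_0,\ldots,v_{m-1}$; for $t=0$ we treat simultaneously the spans with the indices in $E$ omitted, for all $E\not\ni m$. Call an arc {\em deficient} if it supports a linear form that vanishes on $V$ and is not a combination of checks. For each minimal deficient arc choose such a form $\psi$. We claim that some vector $v$ with the prescribed values makes every $\psi(v)$ nonzero. Adding it to $V$ raises the rank on every deficient arc.

By $(*)$, an arc with $2m+1$ points is deficient, so minimal arcs have length at most $\Lambda=(2m+4)/\rho_t$. By minimality, $\psi$ involves both ends of its arc, and the minimal arcs of a circle have distinct right ends. Cut each circle into segments of length $\asymp\Lambda$, and group the forms into {\em clusters} according to $E$ and to the segment containing the right end. Each cluster is linearly independent.

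Let $J$ be the level of $\tau_{t,m}$. Call a check short if $d\le J/2$, and let $S$ be the union of the supports of the other checks. Only $O(\log n)$ points of $S$ lie within $O(\Lambda)$ of a cluster. The short checks in such a neighbourhood are independent on $V$: each type has $O(J/H)$ of them, which is less than the number of its coordinates of level below $J$. Suppose that a combination of the forms in a cluster equals a combination of short checks plus a form supported on $S$. Then these checks and that form lie near the cluster, and if that form is zero, so is the whole combination. Hence, after discarding $O(\log n)$ forms, the cluster is independent modulo the checks and the forms supported on $S$.

Now eliminate the pivots, so that each $\psi$ becomes a nonconstant affine function of the remaining values of $v$. Outside $S$, a cluster involves only variables within $O(\Lambda)$ of it. Colour the clusters with $O(1)$ colours so that those of one colour share no variable outside $S$. The retained forms of each colour are then independent. A point lies in $O(\log n)$ checks, so each variable occurs in $O(\log^2n)$ discarded forms. Lemma~\ref{lem:avoid} proves the claim.

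{\em Sectors of track $t$.} On each circle for which $\tau_{t,m}$ is enabled, we alter $v$ in the two sectors of $\tau_{t,m}$. Set it to zero on $A_t$ and at the slots of the checks with both anchors in $A_t$. The values prescribed for these checks are zero, by our choice of half circles. Restore every other check using an anchor outside $A_t$. No glued point of $\mathcal X_t$ is affected. The result is $v_m$, and (ii) follows. Since a sector has at most one enabled coordinate, an arc of length at most $2n$ is affected for at most one $m$.

To prove (iii), let $V$ be spanned by the vectors in question. If $I$ is deficient, it was deficient at all earlier steps, so its rank increased at every step but at most one. If not, the forms on $I$ vanishing on $V$ are combinations of checks. By $(*)$ and Lemma~\ref{lem:check}, only frozen checks occur. Their supports are disjoint, so each lies in $I$, and the rank is $k-\nu$.
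\end{proof}

For a letter $c$, let $z_{\delta,c}(\tau)$ be the word obtained by adding $c$ to the letter of $z_\delta(\tau)$ at position $0$. This only changes $v_*$ on the last track, so Proposition~\ref{prop:vec} holds for each $c$.

\section{The discrepancy of the list}
We identify words of length $n$ with numbers in $[0,1)$. For a signed multiset $\Sigma$ of such words, with total mass $|\Sigma|$, set
$$\|\Sigma\|=\max_\beta\bigl|\Sigma\{w:w<\beta\}-\beta|\Sigma|\bigr|,$$
where $\beta$ runs over the words of length $n$. Let $[z]$ be the multiset of the $L$ factors of length $n$ of a circular word $z$.

\begin{proposition}\label{prop:list}
For all $\delta$, $c$ and $N$, we have $\bigl\|\sum_{\tau<N}[z_{\delta,c}(\tau)]\bigr\|\lesssim n$.
\end{proposition}
\begin{proof}
Fix $\beta$ and a power $j$ of $b$. The {\em test words} are the words $\beta_1\cdots\beta_{l-1}\gamma$ with $\gamma<\beta_l$, $j\le l<bj$ and $l\le n$. It suffices to show that the errors in their numbers of occurrences add up to $\lesssim n$.

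Let $u$ be the largest host with $G^{u+3}\le bj$, or $u=0$ if there is none. For a test word of length $l$, all lengths and levels below are $l+O(j/G)$. We shall only meet checks that are frozen at such a level and have both zones in an arc of such a length. They belong to hosts $t\le u$ and satisfy
$$H\asymp j,\qquad R\ge G^{u+2},\qquad P\le P^*\le h/3,\quad\text{where }P^*=\lfloor j/\log^2n\rfloor.$$

{\em Step 1: removing a track.} Let $w$ be a word placed on an arc $I$ beginning at $i$. Let $\chi_t(w)$ be the indicator of the times at which $z_{\delta,c}(\tau)$ agrees with $w$ on the tracks up to $t$. Let $t\ge1$, and let $\bar w$ be $w$ with blanks at the multiples of $G^t$. Call $t$ {\em open} if $t\le u$ and the last $3P^*$ letters of $\bar w$ have a period $\le P^*$. Put $w_0=\bar w$. If $t$ is open and $1\le\lambda\le\ell$, let $w_\lambda$ be the periodic continuation of $\bar w$ up to the $\lambda$-th multiple of $G^t$ after $I$. If $t$ is not open, we use only $\lambda=0$. Set
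$$\Omega_\lambda=\chi_{t-1}(w_\lambda)-\chi_{t-1}(w_{\lambda+1}),$$
omitting the second term for the last $\lambda$. These are indicators with sum $\chi_{t-1}(w)$.

Let $J=|w_\lambda|$. We claim that on $\Omega_\lambda$ the checks of track $t$ that are frozen at level $J$ and supported in $I$, together with their equations, are determined by $w,i,\eta,\lambda$. Both zones of such a check lie in $I$. Its markers can be read from $\bar w$, unless the period of a zone persists to the end of $I$. In that case $t$ is open, the same is true of the right zone, and by the theorem of Fine and Wilf the period continues along $w_\lambda$. For $\lambda<\ell$ it fails before the next multiple of $G^t$, which determines the anchors, the slot and the digit in~\eqref{eq:check}. The slot lies outside $I$ exactly when one of the $\lambda$ multiples of $G^t$ after $I$ is $\equiv aG^t\pmod{\ell G^t}$. For $\lambda=\ell$ this always happens. The claim follows.

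Let $\nu$ be the number of these checks and $k=|I\cap X_t|$. Lemmas~\ref{lem:tri} and~\ref{lem:check} give $\nu\ge\theta-\sigma/2-\lambda$, while~\eqref{eq:m} gives $m_t(J)\ge k+\lambda+\sigma-\theta-5$. Thus $k-\nu<m_t(J)$. By Proposition~\ref{prop:vec}, when the coordinates of track $t$ of level at most $J$ vary, the letters on $I\cap X_t$ are uniformly distributed subject to the $\nu$ checks. Let $\omega_\lambda$ be $q^\nu$ if $w$ satisfies these checks, and $0$ otherwise. It depends on $\tau$ only through $\eta$ and the coordinates of track $t$ of level greater than $J$. We obtain
\begin{equation}\label{eq:step}
\chi_t(w)=\sum_\lambda\bigl(q^{-k}\omega_\lambda\Omega_\lambda+\varepsilon_\lambda\bigr),
\end{equation}
where $\varepsilon_\lambda=\Omega_\lambda(\chi_t(w)-q^{-k}\omega_\lambda)$ has mean zero over the coordinates of track $t$ of level at most $J$.

{\em Step 2: the remaining tracks.} Starting with a test word, apply~\eqref{eq:step} for $t=T,\ldots,1$. This leaves $O(1)$ error terms and $O(1)$ multiples of indicators $\chi_0(w')$. Their coefficients depend on $\eta$ through the shifts of $O(1)$ checks, whose moduli $R$ differ by a factor at most $G$. By Lemma~\ref{lem:mark}, the residues of $\eta$ modulo the largest $R$ split into $\lesssim1$ intervals on which the coefficient does not depend on $\eta$. We split these further into $\lesssim1$ sets, each defined by fixing a set $E$ of digits of $\eta$. On each of them we replace $\chi_0(w')$ by $q^{-k'}$, where $k'$ is the number of letters it prescribes. By Proposition~\ref{prop:vec}, applied to $t=0,-1,\ldots,-T$, the error has mean zero on cells of level $|w'|+|E|$.

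Thus $\chi_T(w)$ is a main term plus $\lesssim1$ error terms, each of which sums to zero on the cells of its own level.

{\em Step 3: the main term.} Let $F_t(w)$ be the main term obtained from $\chi_t(w)$. For $t>u$ we have $F_t(w)=q^{-k}F_{t-1}(w)$. For $t\le u$, vary the digit of $G^{t+1}$ in the base $G$ expansion of $\eta$, keeping $i-\eta$ fixed. All relevant zones move together with $I$. The terms $F_{t-1}(w_\lambda)$ do not change, because the checks of earlier hosts use positions only modulo $G^{t+1}$. In $\omega_\lambda$ the only change is that a common $x$, running over $\Z/G\Z$, is added to the numbers $\lfloor\mu'/G^{t+1}\rfloor$. The checks have distinct layers, and for any integers $x_a$ the map
\begin{equation}\label{eq:bij}
x\longmapsto(\operatorname{dig}_a(x+x_a))_{0\le a<\ell}
\end{equation}
is a bijection from $\Z/G\Z$ onto the words of length $\ell$, since it is triangular in the digits of $x$. So $\omega_\lambda$ has average $1$, the sum over $\lambda$ telescopes, and $F_t(w)$ has average $q^{-k}F_{t-1}(w)$. The factors from the later tracks do not change either, since they only count the multiples of $G^{t+1}$ in $I$.

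By descending induction, $F_T(w)$ has average $q^{-l}$ over $(i,\eta)$. Hence $\sum_i(F_T(w)-q^{-l})$ sums to zero on $2D$-cells. It vanishes if $u=0$, and otherwise it is at most $n^{O(1)}q^{-l}$ in absolute value, with $l\ge G^3$. Its contribution is negligible.

{\em Step 4: one error term.} The sum over $\tau<N$ of an error term of level $J$ is bounded by the sum of its absolute values over the $J$-cell containing $N$. Up to a factor $2$, we estimate this track by track, using~\eqref{eq:m} and Proposition~\ref{prop:vec}. A track already replaced by $q^{-k}\omega_\lambda$ contributes a factor at most $q^{2\sigma+\lambda+\nu-\theta}$, because later steps raise the level by less than $G^t$. Any other track contributes at most $q^{2\sigma}\max(1,q^{\nu-\theta})$ solutions. The tracks other than $1,\ldots,u-2$ therefore contribute $\lesssim1$ in total.

If $t$ is open for the test word, so are all smaller hosts, and all continuations in Step 1 follow the same periodic pattern. Let $1\le t\le u-2$, so that $\theta=\ell$. Call a check of track $t$ {\em settled} if its core contains $(i,l)$ and its right zone has no period $\le P$ that persists to the end of the test word. A settled check is supported in the arc of the test word and is frozen at all our levels. So the contribution is zero unless the test word satisfies it, with $f(N)$ in place of $f(\tau)$. Let $s_t$ be the number of settled checks. If $t$ is not open, then $\lambda=0$ and $s_t\ge\ell-\sigma/2$. If $t$ is open and has been replaced, the description of the slots in Step 1 gives $\nu\le s_t+\sigma/2+\ell-\lambda$. Always $\nu\le\ell$. Hence the error for a test word at position $i$ is
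$$\lesssim\prod_{t=1}^{u-2}\max_\eta W_t,$$
where $W_t=0$ if the test word violates a settled check, and otherwise $W_t=q^{s_t}$ for open $t$ and $W_t=1$ for the other $t$.

{\em Step 5: summation.} If $u\le2$, then $j\lesssim1$ and we are done. Otherwise restrict $i$ to one of the $L/j$ aligned intervals of length $j$. Given the test word and $i\bmod G^{t+1}$, the settled checks of track $t$, with their supports and markers relative to $i$, can be chosen in only $(\log n)^{O(1)}$ ways. This follows from Lemma~\ref{lem:mark}, since only $O(1)$ triangles are involved. For open $t$, one list of choices serves for all test words. Indeed, the period of a zone cannot then fail first at the last letter, by the theorem of Fine and Wilf, so the markers are read from $\beta$ itself.

For each choice, \eqref{eq:bij} shows that the settled checks hold for exactly $q^{\ell-s_t}$ values of the base $G$ digit of $G^{t+1}$ in $i$. The sum of $\max_\eta W_t$ over this digit is therefore at most $G(\log n)^{O(1)}$ for open $t$, and at most $q^\sigma$ otherwise.

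Consider the pairs of a position and a test word for which the open hosts among $1,\ldots,u-2$ are $1,\ldots,v$. Their factors $W_1,\ldots,W_v$ are bounded independently of the test word, by weights whose product has sum $\lesssim G^v$ over $i\bmod G^{v+2}$. For each such residue there are $\lesssim j/G^v$ test words. This is clear for $v=0$. For $v\ge1$, either the last position is a multiple of $G^v$, or $\beta$, with blanks at these multiples, has a factor of length $3P^*-1$ whose period $\le P^*$ fails at $\beta_l$. The second case occurs for $O(\log^2n)$ values of $l$. Finally, for each test word the sum over the remaining digits of $i$ is $\lesssim j/G^u\lesssim1$. Each interval thus contributes $\lesssim j$, and the total is $\lesssim L\lesssim n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
We work in the de Bruijn graph whose edges are the words of length $n$. Each circular word is a closed walk, and partners have a common vertex. Put $\Sigma(\tau)=\sum_{\delta,c}[z_{\delta,c}(\tau)]$, and let $\Sigma(Z)$ be the sum of these over a set $Z$ of times. We shall build a closed walk of length at least $q^n$ whose initial parts all have norm $\lesssim n$.

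\subsection{The walk}
A {\em block} is a $G^2$-cell.

\begin{lemma}\label{lem:sweep}
There is $B_0\lesssim1$ with the following property. Let $Z$ be a cell inside a block, and give the circular words of its times integer weights that are at least $B_0$ and $\lesssim1$. From any vertex of $z_{0,0}(\min Z)$ there is a closed walk, called a {\em sweep}, that traverses each word as often as its weight. Up to $\lesssim n$ edges, each of its initial parts is the weighted sum over an initial interval of $Z$.
\end{lemma}
\begin{proof}
Join each time of $Z$ to the one obtained by lowering its first nonzero free coordinate by $1$. This tree has degrees and depth $\lesssim1$, and a depth-first search meets the times in increasing order. Low coordinates are always enabled, so we can follow the search along the words $z_{\delta,0}(\tau)$, using one fixed common vertex for each pair of partners. The pieces used in any one word add up to $\lesssim1$ whole laps. The $2q$ words of a time form a connected set, so we can make their remaining laps when we first reach that time. Only the times on the current branch are incomplete.
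\end{proof}

Number the high coordinates $0,1,\ldots$. A {\em box of height} $k$ is obtained by fixing those of index at least $k$. Boxes of height $0$ are blocks, and any other box $C$ has children $C_0,\ldots,C_{q-1}$.

Put $r=20D$, and choose $5D$ low coordinates of track $-1$ with level greater than $3r$. We call their values the {\em key} $(g,\xi)$, where $g$ has $2D$ letters and $\xi$ has $3D$. Let $g_0=0,g_1,\ldots,g_{3n}$ be distinct values of $g$, consecutive ones differing by $1$ in one letter. For a box $C$ of height $k$, its {\em base} is the time in $C$ with key $(g_k,0)$, with high coordinate $k-1$ equal to $1$ (if $k\ge1$), and with all other free coordinates zero. Let $Z(C,\xi)$ be the $3r$-cell obtained from the base by changing the key to $(g_k,\xi)$.

We move between times by {\em paths} along the words $z_{0,0}(\tau)$. From the base of $C$ we reach $\min Z(C,\xi)$ by changing the key. We reach the base of a child by raising high coordinate $k-2$ to $1$ (if $k\ge2$), then adjusting coordinate $k-1$, and then changing $g_k$ to $g_{k-1}$. To change a coordinate that has a label, we first raise the label to $1$, recursively, and afterwards reset it. This recursion has depth at most $T$. So a path stays in $C$ and consists of $\lesssim1$ {\em pieces}, each at most one lap of a word. For $k\ge2$, every time on it has coordinate $k-1$ or $k-2$ nonzero, and at most $T$ nonzero high coordinates before these. Consequently:
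\begin{itemize}
\item[$(**)$] A box meets the paths of only $O(1)$ of its ancestors.
\end{itemize}

For each box $C$ of positive height we shall select two cells $Z,Z'$ among the $Z(C,\xi)$. To {\em call} such a cell means to go to it, sweep it and return. To {\em visit} a child means to go to its base, perform its walk and return. We always return through the same common vertices, so that the pieces add up to whole laps. The walk of a block is a sweep, and the walk of any other box is:
\begin{center}
call $Z$, visit $C_0$, call $Z$, call $Z'$, visit $C_1,\ldots,C_{q-1}$, call $Z'$.
\end{center}
Our walk is that of the box of all times.

In a call, all weights are $B_1=B_0+1$, apart from some {\em switches}. A switch transfers one unit of weight from $z_{0,c}(\tau)$ to $z_{0,c'}(\tau)$ in the first call of a cell, and makes the opposite transfer in the second. Between the two it is {\em in force}. In the sweep of a block, we choose the weights so that every circular word is traversed exactly $B$ times by the whole walk. By $(**)$ this is possible with $B\lesssim1$.

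At a given moment, give a piece or the sweep of a call the sign $+1$ if it has been traversed and its block has not been swept, $-1$ in the opposite situation, and $0$ otherwise. Apart from the piece or sweep in progress, the walk so far is
\begin{equation}\label{eq:walk}
B\sum_{\tau<N}\Sigma(\tau)+Y_{\rm paths}+Y_{\rm calls}+Y_{\rm switches}.
\end{equation}
Here $Y_{\rm paths}$ is the signed sum of the pieces, $Y_{\rm calls}$ is that of the calls with constant weights $B_1$, and $Y_{\rm switches}$ is the sum of the differences $[z_{0,c'}(\tau)]-[z_{0,c}(\tau)]$ in force. Only the current box and its ancestors contribute to these three terms. The first term has norm $\lesssim n$ by Proposition~\ref{prop:list}.

\subsection{The calls}
So far the vector $v_*$ of track $0$ was an arbitrary function on $\mathcal X_0$. For $Z=Z(C,\xi)$, let $x(Z)$ be the vector of errors $\Sigma(Z)\{w<\beta\}-\beta|\Sigma(Z)|$, indexed by the numbers $\beta$ with $5r$ digits.

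\begin{lemma}\label{lem:random}
This vector $v_*$ can be chosen so that the following hold.
\begin{enumerate}[(i)]
\item For each $C$ there is a nonempty set of values $\xi$ for which $|x(Z(C,\xi))|_\infty\lesssim\sqrt n$, and the average of these vectors has sup norm at most $1$.
\item Fix a block, and consider all boxes $C$ containing it and all $\xi$. Any word of length $r/2$ occurs $\lesssim n$ times in the circular words on their paths, and any word of length $5r$ occurs $\lesssim n$ times in those of the cells $Z(C,\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the values of $v_*$ independently and uniformly.

(i) On an arc of length $5r$, the letters of each track $t\ne0$ are uniformly distributed over $Z$ for each history, by Proposition~\ref{prop:vec}. Hence $x(Z)$ is a function of $v_*$ with mean zero. At each position all words of length $3r$ occur equally often in $Z$, namely $\lesssim1$ times. So each position contributes $\lesssim1$ to $x(Z)$, and each value of $v_*$ has influence $\lesssim1$. A cell depends on $\lesssim n$ values, and for fixed $C$ each value affects at most two cells. McDiarmid's inequality~\cite{M} bounds the probability of a deviation $y$ by $2\exp(-2y^2/\sum c_i^2)$, where the $c_i$ are the influences. Thus a signed sum of one entry from each of $k$ distinct cells is $\lesssim n\sqrt k$, except with probability $\exp(-Gn)$. Apply this to all such sums with $k=n$, and to the sums of a fixed entry over all $n^3$ cells. Over all $C$, these are $\exp(O(n\log n))$ events. It follows that fewer than $n$ cells violate the bound $\lesssim\sqrt n$, and that the sum over the others is $\lesssim n^{5/2}$.

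(ii) An occurrence prescribes $v_*$ at all but two of its positions. A point of $\mathcal X_0$ belongs to at most two histories, and a history determines the key. Only $\lesssim1$ times on the paths have a given key. Likewise the key determines the cell, in which a word of length $5r$ occurs $\lesssim1$ times at each position. So if the bound fails, there are $n$ occurrences with disjoint sets of points in $\mathcal X_0$. For a given block and word, this has probability at most $(n^7q^{2-r/2})^n$ in the first case and $(n^7q^{3r}q^{2-5r})^n$ in the second. There are at most $q^{3n+5r}$ choices of a block and a word.
\end{proof}

We select $Z$ and $Z'$ from the top down, by Spencer's hyperbolic cosine method~\cite{Sp}. Let $\Phi(x)=\sum_\beta\cosh(x_\beta/\Lambda)$, where $\Lambda$ is $n$ times a sufficiently large absolute power of $G$. Attach the zero vector to the top box, and suppose that $x$ is attached to $C$. For $|y|\le1$ we have $\cosh(s+y)\le(1+y^2)\cosh s+y\sinh s$. Averaging over the set in Lemma~\ref{lem:random}(i), we find $Z,Z'$ with
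$$\Phi(x+B_1x(Z)),\ \Phi(x-B_1x(Z'))\le(1+1/n)\Phi(x).$$
Attach the first of these vectors to $C_0$ and the second to the other children. Then $\Phi\le e^3q^{5r}$ throughout, so all attached vectors are $\lesssim n$.

The base of $C$ lies in the first block of $C_1$. Therefore $C$ contributes $B_1\Sigma(Z)$ to $Y_{\rm calls}$ during the visit to $C_0$, and $-B_1\Sigma(Z')$ during the later visits, once that block has been swept. At most one ancestor has entered its child $C_1$ without having swept that block. So the errors of $Y_{\rm calls}$ at the numbers with $5r$ digits are within $\lesssim n$ of the vector attached to the current box. Lemma~\ref{lem:random}(ii) bounds the mass between two consecutive such numbers, and we get
\begin{equation}\label{eq:calls}
\|Y_{\rm calls}\|\lesssim n.
\end{equation}

\subsection{The switches}
For every $m\le L$ there is a {\em target} word of length $m$ whose $m$ shifts have norm $\lesssim1$, whatever letters follow it. Indeed, write $m=\sum m_kq^k$ in base $q$ and concatenate $m_k$ de Bruijn words of order $k$ for each $k$. Each of these contributes $O(k+1)$. In particular, a target contains any word of length $r/2$ only $\lesssim1$ times.

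All paths are now fixed. Let $Y(C)$ be the value of $Y_{\rm paths}$ when the walk of $C$ begins; it is zero for the top box. If $C^+$ is the parent of $C$, then $Y(C)-Y(C^+)$ is a signed sum of $\lesssim1$ pieces, by $(**)$. The switches of a box $C$ of positive height will cancel these pieces.

The prefixes of length $r$ of the edges of a piece are the factors of a word $w$. Replace the letters of $w$, other than the first and last $r$, by those of a target, one at a time from left to right. We imitate each replacement by a switch. Give it a {\em tag}, a word of length $r$ encoding the height of $C$ and a serial number. Every word of length $3r$ occurs at every position in $Z$. So there is a word $z_{0,c}(\tau)$ with $\tau\in Z$ that reads: the tag, the $r$ letters before the letter being replaced, that letter at position $0$, and the next $r-1$ letters. Let $z_{0,c'}(\tau)$ have the new letter at position $0$. We switch from $c$ to $c'$ if the piece has sign $+$, and from $c'$ to $c$ otherwise. Distinct tags give distinct times, so the weights stay at least $B_0$. We do the same in $Z'$.

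Let $Y$ be the sum of $Y(C)$ and of one set of switches for each of $C$ and its ancestors. We claim that $\|Y\|\lesssim n$. On prefixes of length $r$, a switch has the same effect as the replacement it imitates. So on these prefixes $Y$ is a signed sum of $\lesssim n$ targets, each up to $O(r)$ edges. This gives the bound when $\beta$ has $r$ digits.

For general $\beta$ we must also count the edges between $\beta$ and its truncation to $r$ digits. The pieces contribute $\lesssim n$ by Lemma~\ref{lem:random}(ii), since the sign of a piece changes at most twice. For a switch, consider the two edges that begin $y$ letters before position $0$, where $0\le y<n$. If $y<r$, they contribute only if one of them begins with $\beta_1\cdots\beta_r$. If $y\ge r$, they cancel unless their first $y$ letters are those of $\beta$. Thus, for $y<2r$, a contribution forces one of $O(r)$ factors of $\beta$ of length $r/2$ to occur in $w$ or in the target near the replaced letter, unless that letter is within $O(r)$ of an end of $w$. This happens $\lesssim n$ times in all. For each $y\ge2r$, the word $\beta$ determines the tag, so at most one switch contributes. The claim follows.

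If $C$ is the current box, then $Y_{\rm paths}$ differs from $Y(C^+)$ by $\lesssim1$ pieces. Also, any subset of the $\lesssim n$ switches of one call has norm $\lesssim n$, by the argument with the tags. Applying the claim to $C^+$, when it exists, we obtain
\begin{equation}\label{eq:paths}
\|Y_{\rm paths}+Y_{\rm switches}\|\lesssim n.
\end{equation}

\subsection{Conclusion}
Apart from switches and from $\lesssim1$ exceptional words, the weights in a sweep are constant on each of $O(1)$ intervals of times. By Lemma~\ref{lem:sweep} and Proposition~\ref{prop:list}, a sweep in progress has norm $\lesssim n$. Together with~\eqref{eq:walk}, \eqref{eq:calls} and~\eqref{eq:paths}, this shows that every initial part of the walk has norm $\lesssim n$.

If $\alpha$ is the number spelled by the walk in base $q$, then for $N\le q^n$ the first $N$ points $\{q^k\alpha\}$ have counting error $\lesssim n$ on every interval. The same holds for the points $\{b^sq^k\alpha\}$ with $b^s<q$, since the preimage of an interval under multiplication by $b^s$ consists of at most $q$ intervals. Hence $ND_N(\alpha)\lesssim n$ in base $b$. Truncating the expansion and continuing it arbitrarily affects only $O(n)$ of the edges that begin before the cut.

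Let $\Delta_m$ be the least number for which some word of length $b^m$ in base $b$ satisfies $ND_N(\alpha)\le\Delta_m$ for all $N\le b^m$ and all $\alpha$ beginning with that word. Consecutive admissible values of $n$ have ratio $b^D$, so for large $m$ we can take $m\le n\le b^Dm$. We obtain $\Delta_m\le m^{1+C/T}$ for large $m$, with $C$ absolute. As $T$ is arbitrary, $\Delta_m\le m^{1+o(1)}$.

Finally, let the expansion of $\alpha$ be the concatenation of such words for $m=1,2,4,\ldots$. If its $N$-th digit lies in the word with $m=2^k$, then $2^k=O(\log N)$ and
$$ND_N(\alpha)\le\sum_{s\le k}\Delta_{2^s}\le(\log N)^{1+o(1)}.$$
This proves Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\bibitem{AT} N. Alon and M. Tarsi, A nowhere-zero point in linear mappings, {\em Combinatorica} 9 (1989), 393--395.
\bibitem{AGLP} B. Awerbuch, A. V. Goldberg, M. Luby and S. A. Plotkin, Network decomposition and locality in distributed computation, {\em Proc. 30th FOCS} (1989), 364--369.
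\bibitem{BC} V. Becher and O. Carton, Normal numbers and nested perfect necklaces, {\em J. Complexity} 54 (2019), 101403.
\bibitem{FW} N. J. Fine and H. S. Wilf, Uniqueness theorems for periodic functions, {\em Proc. Amer. Math. Soc.} 16 (1965), 109--114.
\bibitem{HL1} R. Hofer and G. Larcher, The exact order of discrepancy for Levin's normal number in base 2, {\em J. Th\'eor. Nombres Bordeaux} 35 (2023), 999--1023.
\bibitem{HL2} R. Hofer and G. Larcher, Discrepancy bounds for normal numbers generated by necklaces in arbitrary base, arXiv:2211.04212.
\bibitem{K} N. M. Korobov, Numbers with bounded quotient and their applications to questions of Diophantine approximation, {\em Izv. Akad. Nauk SSSR Ser. Mat.} 19 (1955), 361--380.
\bibitem{L} M. B. Levin, On the discrepancy estimate of normal numbers, {\em Acta Arith.} 88 (1999), 99--111.
\bibitem{Li} N. Linial, Locality in distributed graph algorithms, {\em SIAM J. Comput.} 21 (1992), 193--201.
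\bibitem{M} C. McDiarmid, On the method of bounded differences, in {\em Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.
\bibitem{S} W. M. Schmidt, Irregularities of distribution VII, {\em Acta Arith.} 21 (1972), 45--50.
\bibitem{Sp} J. Spencer, Balancing games, {\em J. Combin. Theory Ser. B} 23 (1977), 68--74.
\end{thebibliography}
\end{document}
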